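\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[L\'evy driven SDEs with BV drift]
{Uniqueness and $L^1$ semigroup generation for L\'evy driven SDEs with BV drift and degenerate Sobolev noise}
\author{Claude}
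\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H10, 35Q84, 47D07, 60G51, 34A12, 26B30}
\keywords{Pathwise uniqueness, Fokker-Planck equation, semigroup generation, bounded variation, DiPerna-Lions theory, L\'evy process}

\begin{abstract}
We prove pathwise uniqueness, among solutions with locally bounded densities, for L\'evy driven SDEs whose drift has bounded variation and whose diffusion and small jump coefficients belong to $H^1$. The noise may degenerate, the L\'evy measure is arbitrary, and nothing is assumed about the divergence of the drift. The jumps need not be invertible, but they must not send mass into null sets. It follows that the non-local Fokker-Planck equation has at most one locally bounded probability solution. We also obtain a necessary and sufficient condition for the Fokker-Planck operator to generate a regular Markov semigroup on $L^1$. These results extend uniqueness theorems of Ambrosio and of Bianchini and Bonicatto from ODEs to SDEs. Without noise, the argument is a new and short proof that a nearly incompressible BV vector field has a unique flow.
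\end{abstract}
\maketitle

\section{Introduction}

In this paper we prove uniqueness and $L^1$ generation results for L\'evy driven SDEs in $\Rd$ with irregular coefficients and possibly degenerate noise. The equations are
\begin{equation}\label{sde}
\begin{split}
dY_t={}&b(t,Y_t)\,dt+\sigma(t,Y_t)\,dW_t\\
&+\int_{|z|<1}p(t,Y_{t-},z)\tilde N(dz,dt)+\int_{|z|\ge1}p(t,Y_{t-},z)N(dz,dt).
\end{split}
\end{equation}
Here $W$ is a finite-dimensional Brownian motion, $N$ is a Poisson random measure with marks $z\in\R^m$ and intensity $\nu(dz)dt$, and $\tilde N$ is the compensated measure. With $a=\sigma\sigma^T$, the generator of \eqref{sde} is
\begin{equation}\label{gen}
L^*\phi=b\cdot D\phi+\frac12\sum_{i,j}a_{ij}\partial_i\partial_j\phi
+\int\big[\phi(\cdot+p)-\phi-1_{|z|<1}\,p\cdot D\phi\big]\nu(dz).
\end{equation}
Its formal adjoint $L$ is the Fokker-Planck (FP) operator, and densities of $Y_t$ solve the FP equation
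\begin{equation}\label{fp}
\partial_tu=Lu.
\end{equation}

Chen and Jakobsen \cite{CJ} studied the generation of a contraction semigroup on $L^1$ by $L$. They allow general L\'evy measures and non-invertible jumps. Their coefficients are Lipschitz and somewhat smoother, and they identify uniform ellipticity of $a$ as the main restriction. The underlying question is when \eqref{sde} and \eqref{fp} determine one and only one evolution of densities.

Densities see the coefficients only up to null sets. It is therefore natural to replace It\^o's Lipschitz condition by its integrated form: with $\delta_hf(x)=f(x+h)-f(x)$,
\begin{equation}\label{mean}
\int_0^T\!\!\int_{B_R}\Big(|h|\,|\delta_hb|+|\delta_h\sigma|^2+\int_{|z|<1}|\delta_hp|^2\,\nu(dz)\Big)dx\,dt\le C_R|h|^2
\end{equation}
for all $R>0$ and $|h|\le1$. This says that $b$ has bounded variation (BV) and that $\sigma$ and $p$ have square integrable gradients. In particular $b$ may be discontinuous, and $\dv b$ may be a singular measure.

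\emph{Our main result is that \eqref{mean} implies pathwise uniqueness among solutions with locally bounded densities, provided the jumps do not send mass into null sets. No ellipticity and no condition on $\dv b$ is needed.}

Uniqueness for \eqref{fp} follows. We then show that $L$ generates a regular Markov semigroup on $L^1$ if and only if $Lw\le\lambda w$ for some $\lambda$ and some positive, locally bounded $w$. This semigroup is unique and gives the densities of strong solutions of \eqref{sde}. The proviso on the jumps cannot be dropped, and uniqueness can fail if the right-hand side of \eqref{mean} is multiplied by $\log(1/|h|)$.

The idea of the proof is easiest to see on the line. Suppose that two solutions branch, and run $n$ copies of this pair with the same noise and independent initial points. If different copies do not cross, the $n$ gaps that open are disjoint. Their total length then grows at a rate of at most $|Db|(\R)$, so a typical gap has length $O(1/n)$. Since $n$ is arbitrary, there is no gap.

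In $\Rd$ we implement this idea at a small scale $h$, with $n=h^{-d}$ copies, in three steps. First, a two-point estimate shows that branching can only occur on the set that carries the singular part $D^sb$ of $Db$. By Alberti's rank one theorem \cite{Al}, nearby gaps then open in almost the same direction. Second, we must know that the copies do not pile up. The bound on the densities does not say this, because it concerns an average over the noise. We prove an entropy estimate for the empirical measure of the copies, and conclude that they stay spread out once a small fraction is removed. Third, we surround each gap by a tube of radius $h$. Other particles enter a tube essentially only through its ends, so the tubes have bounded overlap. The one-dimensional count then applies.

Let us now describe earlier work. For ODEs, DiPerna and Lions \cite{DL} treated Sobolev vector fields. Ambrosio \cite{Am} used the rank one theorem to treat BV fields with absolutely continuous divergence. Bianchini and Bonicatto \cite{BB} proved uniqueness for nearly incompressible BV fields, whose divergence can be singular, and thereby settled Bressan's compactness conjecture \cite{Br}. The idea of controlling the flux across the sides of thin cylinders is central in \cite{BB}, and our tubes are related to it. Direct estimates on pairs of trajectories go back to Crippa and De Lellis \cite{CDL}. Nguyen \cite{Ng} extended them to BV fields with integrable divergence.

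For degenerate diffusions, Figalli \cite{Fi} allows BV drifts with absolutely continuous divergence when $a$ does not depend on $x$. Li and Luo \cite{LL} treat such drifts when $\sigma$ is smooth. Le Bris and Lions \cite{LBL} consider Sobolev drifts and $\sigma\in H^1$ under bounds on the divergence. Other results for rough coefficients can be found in \cite{FLT,RZ,Tr} and in the recent papers \cite{Gr,LM}, and Zhang \cite{Zh} treats Sobolev drifts with jumps. The closest result to ours is due to Champagnat and Jabin \cite{ChJ}. It gives pathwise uniqueness among solutions with bounded densities for $b\in W^{1,1}$ and $\sigma\in H^1$, without jumps.

To the best of our knowledge, pathwise uniqueness for $b\in BV$ and degenerate $\sigma\in H^1$ is new even if $\dv b=0$ and there are no jumps. We also know of no earlier extension of the theorem of Bianchini and Bonicatto to degenerate SDEs.

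\subsection*{Outline.}
Section \ref{s:main} contains the assumptions and the results. In Section \ref{s:proof} we derive uniqueness and generation from three propositions. The two-point estimate, the entropy estimate and the count of tubes are given in Sections \ref{s:two}, \ref{s:ent} and \ref{s:tube}. Section \ref{s:fp} deals with the FP equation.

\subsection*{Notation}
$B(x,r)$ is an open ball, $B_r=B(0,r)$, $|A|$ is Lebesgue measure, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The symbol $D$ denotes derivatives in space. We write $b_t=b(t,\cdot)$ and regard $Db=dt\otimes Db_t$ as a measure on $\R^{1+d}$ carried by $(0,T)\times\Rd$. Its singular part with respect to Lebesgue measure is $D^sb=dt\otimes D^sb_t$. Constants $c,C>0$ may change from line to line.

\section{Uniqueness and semigroup generation}\label{s:main}

The coefficients are Borel functions and $T>0$ is fixed. We use the following assumptions:
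\begin{itemize}
\item[\bf(H1)] For all $R>0$,
\[
\int_0^T\big(\|b(t,\cdot)\|_{BV(B_R)}+\|\sigma(t,\cdot)\|^2_{H^1(B_R)}\big)dt<\infty.
\]
\item[\bf(H2)] For all $R>0$,
\[
\int_0^T\!\!\int_{|z|<1}\|p(t,\cdot,z)\|^2_{H^1(B_R)}\,\nu(dz)\,dt<\infty.
\]
\item[\bf(H3)] $\nu(\{0\})=0$ and $\int(1\wedge|z|^2)\nu(dz)<\infty$.
\smallskip
\item[\bf(J)] (Non-singular jumps) If $A\subset[0,T]\times\Rd$ is a Borel set with $|A|=0$, then $(t,x+p(t,x,z))\notin A$ for $dt\,dx\,\nu(dz)$-a.e.\ $(t,x,z)$.
\end{itemize}
Apart from the integrability of the coefficients themselves, (H1) and (H2) are equivalent to \eqref{mean}. The large jumps need no regularity and no moments.

\begin{defn}
A \emph{solution} of \eqref{sde} is a c\`adl\`ag adapted process on $[0,T]$ that satisfies \eqref{sde} on some filtered probability space. The filtration satisfies the usual conditions, and $W$ and $N$ are a Brownian motion and a Poisson measure relative to it. The solution is \emph{strong} if it is adapted to the completed filtration of $Y_0$, $W$ and $N$. It is \emph{regular} if for every $R>0$ there is $C_R$ such that
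\[
\Pb(Y_t\in A)\le C_R|A|\qquad\text{for all $t\in[0,T]$ and all Borel sets }A\subset B_R.
\]
\end{defn}

The main result of the paper is the following.

\begin{thm}[Pathwise uniqueness]\label{t:path}
Assume (H1) -- (H3) and (J). Two regular solutions of \eqref{sde} with the same noise and the same initial value are indistinguishable. Moreover, every regular solution is strong, and its law is determined by its initial law. If $D^sb=0$, then (J) is not needed.
\end{thm}

For the FP equation we add a linear growth condition:
\begin{itemize}
\item[\bf(G)] $|b|^2+|\sigma|^2+\int_{|z|<1}|p|^2\nu(dz)\le C\langle x\rangle^2$ for all $(t,x)$.
\end{itemize}
Then $L^*\phi$ is bounded for $\phi\in C_c^\infty(\Rd)$, see Section \ref{s:fp}. A \emph{probability solution} of \eqref{fp} is a measurable family $(u_t)_{t\in[0,T]}$ of probability densities such that
\begin{equation}\label{weak}
\int\phi\,u_t\,dx=\int\phi\,u_0\,dx+\int_0^t\!\!\int u_r\,L^*\phi\,dx\,dr
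\end{equation}
for all $t\in[0,T]$ and $\phi\in C_c^\infty(\Rd)$.

\begin{thm}[The FP equation]\label{t:fp}
Assume (H1) -- (H3), (J) and (G). For given $u_0$, there is at most one probability solution of \eqref{fp} in $L^\infty_{\rm loc}([0,T]\times\Rd)$. If it exists, it consists of the densities of a strong solution of \eqref{sde}.
\end{thm}

Now let the coefficients be independent of $t$. For $u,f\in L^1(\Rd)$ we write $Lu=f$ if $\int uL^*\phi=\int f\phi$ for all $\phi\in C_c^\infty$. An \emph{FP semigroup} is a strongly continuous semigroup $S_t$ of positive, mass preserving operators on $L^1(\Rd)$ whose generator is a restriction of $L$. Such operators are contractions. We call the semigroup \emph{regular} if $\int_0^\infty e^{-\lambda t}S_tf\,dt$ is locally bounded for some $\lambda>0$ and some $f\in L^1$ with $f>0$ a.e. The following condition plays the role of near incompressibility:
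\begin{itemize}
\item[\bf(C)] There are $\lambda\ge0$ and $w\in L^\infty_{\rm loc}(\Rd)$ with $w>0$ a.e.\ such that
\[
\int w\,L^*\phi\,dx\le\lambda\int w\,\phi\,dx\qquad\text{for all }0\le\phi\in C_c^\infty(\Rd).
\]
\end{itemize}
The left-hand side is well defined in $(-\infty,\infty]$, since $L^*\phi\ge0$ outside the support of $\phi$. For $w=1$ and additive jumps, (C) reads $\frac12\sum\partial_i\partial_ja_{ij}-\dv b\le\lambda$ in the sense of distributions.

\begin{thm}[Semigroup generation]\label{t:gen}
Assume (H1) -- (H3), (J) and (G), with coefficients independent of $t$. A regular FP semigroup exists if and only if (C) holds, and it is then unique. In that case, for every probability density $u_0$ there is a strong solution of \eqref{sde} with densities $S_tu_0$.
\end{thm}

The entropy estimate in our proof is of independent interest. It shows that the random flow preserves absolute continuity, with no assumption on $\dv b$ or $\dv\sigma$. We state it in the simplest case. Let $\Phi(r)=r\log(1+r)$.

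\begin{thm}[Entropy estimate]\label{t:ent}
Assume (H1), $p=0$, and
\[
V:=\int_0^T\big(|Db_t|(\Rd)+\|D\sigma_t\|_{L^2(\Rd)}^2\big)dt<\infty.
\]
Let $Y$ be a solution with densities $u_t\le C_0$. Then for each $t$, the conditional law of $Y_t$ given $W$ almost surely has a density $v_t$, and
\[
\E\int\Phi(v_t)\,dx\le\int\Phi(u_0)\,dx+C_d\,C_0V.
\]
\end{thm}

\begin{rem}\label{r:main}
{\bf(a)} By the area formula, (J) holds if $p(t,\cdot,z)$ is approximately differentiable and $\det(1_d+Dp)\ne0$ almost everywhere. No injectivity or lower bound is required. In particular, (J) is automatic if $p=\gamma(x)z$ with $\gamma\in H^1_{\rm loc}$ and $\nu$ is absolutely continuous or stable. Indeed, the determinant then has finitely many zeros on each ray in the $z$-space.

{\bf(b)} Assumption (J) cannot be dropped. Let $d=m=1$, $b=\sgn x$, $\sigma=0$, $\nu=\delta_1$ and $p=-x$. After each jump to the origin, a solution can leave with unit speed in either direction. Always leaving to the right and always leaving to the left give different densities, both bounded by $\|u_0\|_\infty+1$. In this example the adjoint of the large jump operator does not map $L^1$ into $L^1$, so a condition like (J) is also needed in \cite[Proposition 3.2(c)]{CJ}.

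{\bf(c)} The other restrictions are needed even without noise. Depauw's example of non-uniqueness \cite{De} misses \eqref{mean} only by a factor $\log(1/|h|)$. Locally bounded densities cannot be replaced by integrable ones in Theorem \ref{t:path}, see \cite{BCD}. Theorem \ref{t:fp} fails for signed solutions: if $b=\sgn x$, then $\sgn(x)1_{|x|<t}$ solves \eqref{fp} with zero initial data.

{\bf(d)} Under our assumptions $L$ need not map $C_c^\infty$ into $L^1$. For this reason Theorem \ref{t:gen}, unlike the result of \cite{CJ}, is not a statement about the closure of $L$ on $C_c^\infty$.

{\bf(e)} An example covered by Theorems \ref{t:path} -- \ref{t:gen} is the kinetic system
\[
dX=\alpha(X)V\,dt,\qquad dV=F(X)\,dt+\sigma(X)\,dW+\gamma(X)\,dZ.
\]
Here $Z$ is any L\'evy process, $F\in BV_{\rm loc}$ and $\sigma,\gamma\in H^1_{\rm loc}$ have linear growth, and $\alpha\in BV_{\rm loc}$ lies between two positive constants. The jumps preserve Lebesgue measure, and (C) holds with $w=1/\alpha$ and $\lambda=0$. The divergence of the drift is in general a singular measure of both signs.
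\end{rem}

\section{Branching and proof of uniqueness and generation}\label{s:proof}

Assume (H1) -- (H3), and let $X$ and $Y$ be regular solutions with the same noise and $X_0=Y_0$. Fix $R>0$ and put
\begin{gather*}
\Delta_t=X_t-Y_t,\qquad \tau=\inf\{t:\Delta_t\ne0\}\wedge T,\\
T_R=\inf\{t:|X_t|\vee|Y_t|\ge R\}\wedge T.
\end{gather*}
The integrands in the equation for $\Delta$ vanish up to time $\tau$, so $\Delta_\tau=0$. Let $C_0$ bound the densities of $X_t$ and $Y_t$ on $B_R$.

In all estimates we stop at $T_R$. We may therefore multiply $b$, $\sigma$ and $1_{|z|<1}p$ by a smooth cut-off which equals $1$ on $\bar B_R$, and assume that (H1) and (H2) hold with $\Rd$ in place of $B_R$.

Recall that $|f(x)-f(y)|\le C_d|x-y|(\mathcal M|Df|(x)+\mathcal M|Df|(y))$ at Lebesgue points of $f\in H^1(\Rd)$, where the maximal operator $\mathcal M$ is bounded on $L^2$, see \cite{Ha}. Hence there are Borel functions $g_0$ and $g$, set equal to $+\infty$ at exceptional points, such that for all $x\neq y$ and $|z|<1$,
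\begin{equation}\label{haj}
\begin{split}
|\sigma(t,x)-\sigma(t,y)|&\le|x-y|\big(g_0(t,x)+g_0(t,y)\big),\\
|p(t,x,z)-p(t,y,z)|&\le|x-y|\big(g(t,x,z)+g(t,y,z)\big),
\end{split}
\end{equation}
and
\[
\Gamma:=g_0^2+\int_{|z|<1}g^2\,\nu(dz)\in L^1([0,T]\times\Rd).
\]

We record where the two solutions separate in the \emph{branching measure}
\[
\beta(A)=\Pb\big(\tau<T_R,\ (\tau,X_\tau)\in A\big).
\]

\begin{prop}\label{p:two}
Assume (H1) -- (H3). Then $\beta\le C|D^sb|$.
\end{prop}

Call $t\le T_R$ a \emph{bad time} if $N$ has an atom $(z,t)$ such that either $|z|\ge1$, or $|z|<1$ and $g(t,X_{t-},z)\vee g(t,Y_{t-},z)>\frac14$. The expected number of bad times is at most $T\nu(|z|\ge1)+32C_0\|\Gamma\|_{L^1}<\infty$. For $s\in(0,T)$, let $\zeta_s$ be the minimum of $T_R$ and the first bad time strictly after $s$. The next result is the heart of the paper.

\begin{prop}\label{p:tube}
Assume (H1) -- (H3). Then $\Pb(s<\tau<\zeta_s)=0$ for every $s\in(0,T)$.
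\end{prop}

The last ingredient concerns \eqref{fp}, with the original coefficients.

\begin{prop}\label{p:fp}
Assume (H3) and (G).

{\bf(a)} Every probability solution of \eqref{fp} consists of the densities of a solution of \eqref{sde}.

{\bf(b)} Let the coefficients be independent of $t$ and assume (C). For every probability density $u_0\le c_0w$ there is a probability solution with $u_t\le c_0e^{\lambda t}w$.
\end{prop}

These propositions are proved in Sections \ref{s:two}, \ref{s:tube} and \ref{s:fp}.

We repeatedly use the construction of Yamada and Watanabe, see \cite{BLP,Ku14}. Suppose we are given finitely many c\`adl\`ag adapted processes, each on a filtered space carrying the noise $(W,N)$. They can be realized on one space, with a common noise, so that they are \emph{conditionally independent} given this noise. The conditional law of each process up to time $t$ depends only on the noise up to time $t$. Hence $W$ and $N$ remain a Brownian motion and a Poisson measure for the joint filtration, and each process satisfies the same stochastic equation as before.

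\begin{proof}[Proof of Theorem \ref{t:path}]
We claim that $\Pb(\tau<T_R)=0$. If $D^sb=0$, this is Proposition \ref{p:two}. In general, let $A\subset(0,T)\times\Rd$ be a Borel set with $|A|=0$ that carries $|D^sb|$. By Proposition \ref{p:two}, $(\tau,X_\tau)\in A$ almost surely on $\{\tau<T_R\}$. In particular $\tau>0$ there.

Since $X_t$ has a density, (J) gives
\[
\E\int_0^T\!\!\int1_A\big(t,X_{t-}+p(t,X_{t-},z)\big)N(dz,dt)=0
\]
for the original coefficient $p$. So on $\{\tau<T_R\}$, almost surely $N$ has no atom at time $\tau$, and $\tau$ is not a bad time. There are finitely many bad times, so $s<\tau<\zeta_s$ for some rational $s$. The claim follows from Proposition \ref{p:tube}.

Letting $R\to\infty$ we get $\tau=T$, that is, $X=Y$. Regularity depends only on the law of a solution, so it is preserved by the construction above. The remaining assertions therefore follow from the Yamada-Watanabe argument.
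\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fp}]
By \eqref{weak}, local bounds on $u_t$ for a.e.\ $t$ extend to all $t$. Hence the solution given by Proposition \ref{p:fp} (a) is regular, and Theorem \ref{t:path} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gen}]
Let $S_t$ be a regular FP semigroup, and let $w=\int_0^\infty e^{-\lambda t}S_tf\,dt$ be as in the definition. Then $w>0$ a.e.\ by strong continuity, and $Lw=\lambda w-f$. So (C) holds. Moreover $S_tw\le e^{\lambda t}w$.

Let $S_t'$ be a second regular FP semigroup, with corresponding function $w'$. If $u_0\le C(w\wedge w')$ is a probability density, then $S_tu_0$ and $S_t'u_0$ are locally bounded probability solutions, and they agree by Theorem \ref{t:fp}. Such $u_0$ span a dense subspace of $L^1$, so $S_t=S_t'$.

Conversely, assume (C). Let $\mathcal K$ be the cone of all $u_0\in L^1$ with $0\le u_0\le c_0w$ for some $c_0$. By Proposition \ref{p:fp} (b) and Theorem \ref{t:fp}, for $u_0\in\mathcal K$ there is exactly one non-negative, locally bounded solution $S_tu_0$, $t\geq0$, of \eqref{weak} with constant mass. It satisfies $S_tu_0\le c_0e^{\lambda t}w$. By uniqueness, $S_t$ is additive and positively homogeneous on $\mathcal K$, and $S_{t+r}=S_tS_r$. The space $\mathcal K-\mathcal K$ is a dense sublattice of $L^1$, so $S_t$ extends to a semigroup of positive, mass preserving contractions.

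For $u_0\in\mathcal K$, the orbit is continuous in the sense of distributions, locally bounded and of constant mass. Hence it is weakly continuous in $L^1$, and by density so is every orbit. A weakly continuous semigroup is strongly continuous \cite[Theorem I.5.8]{EN}. Identity \eqref{weak} extends to all $u_0\in L^1$, so the generator is a restriction of $L$. The bound $S_tu_0\le c_0e^{\lambda t}w$ shows that the semigroup is regular.

Finally, split a probability density $u_0$ along the sets $\{j\le u_0/w<j+1\}$, $j\ge0$. Theorem \ref{t:fp} gives a strong solution for each normalized piece. Using these solutions on the corresponding events for $Y_0$, we get a strong solution with densities $S_tu_0$.
\end{proof}

\section{Two-point estimates -- proof of Proposition \ref{p:two}}\label{s:two}

For a Borel vector field $f\in BV(\Rd)$ and $r>0$, define at every point
\[
G_rf(x)=\frac1{r|B_r|}\int_{B(x,r)}|f(x)-f(y)|\,dy.
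\]
Let $\cT_r(x,y)$ be the closed $r$-neighborhood of the segment $[x,y]$.

\begin{lem}\label{l:bv}
{\bf(a)} If $|x-y|\le r$, then $|f(x)-f(y)|\le2^dr\big(G_rf(x)+G_rf(y)\big)$.

{\bf(b)} For all $x$ and $y$,
\[
|f(x)-f(y)|\le r\big(G_rf(x)+G_rf(y)\big)+C_d\,r^{1-d}|Df|\big(\cT_r(x,y)\big).
\]

{\bf(c)} $G_rf\le\kappa_r*|Df|$ a.e., where $\kappa_r$ is an even probability density supported in $\bar B_r$.
\end{lem}

\begin{proof}
For (a), compare $f(x)$ and $f(y)$ with the mean of $f$ over $B(\frac{x+y}2,\frac r2)$.

For (b), let $f_r(x)$ be the mean of $f$ over $B(x,r)$. Then $|f-f_r|\le rG_rf$. If $f$ is smooth,
\[
|f_r(x)-f_r(y)|\le\frac{|x-y|}{|B_r|}\int_0^1|Df|\big(B(x+\alpha(y-x),r)\big)d\alpha\le\frac{2r}{|B_r|}|Df|\big(\cT_r(x,y)\big),
\]
since a ball of radius $r$ meets the segment in a set of length at most $2r$. The resulting bound extends to $f\in BV$ by mollification, as the tube is closed.

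For (c) and smooth $f$, use $|f(x+y)-f(x)|\le r\int_0^1|Df(x+\alpha y)|d\alpha$ for $y\in B_r$. Take for $\kappa_r$ the density of $\alpha y$, with $(\alpha,y)$ uniform in $[0,1]\times B_r$. The general case again follows by mollification.
\end{proof}

For time dependent fields, $G_r$ acts in the space variable.

\begin{lem}\label{l:loc}
Let $O\subset\R^{1+d}$ be open. Let $\varrho_h$ be functions on $[0,T]\times\Rd$ with $0\le\varrho_h\le2C_0$ and $\iint\varrho_h\to0$ as $h\to0$. Assume that $\varrho_h$ vanishes outside the $\delta$-neighborhood of $O$, where $\delta=\delta(h)\to0$. Then for every constant matrix $P$ and all radii $r=r(h)\to0$,
\[
\iint\varrho_h\Gamma\to0\qquad\text{and}\qquad\limsup_{h\to0}\iint\varrho_h\,G_r(Pb)\le2C_0\,|PD^sb|(\bar O).
\]
\end{lem}

\begin{proof}
The functions $\varrho_h$ are bounded and tend to zero in measure, so $\iint\varrho_hF\to0$ for every $F\in L^1$. This gives the first claim.

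By Lemma \ref{l:bv} (c), the second integral is at most $\iint(\kappa_r*\varrho_h)\,d|PDb|$. The functions $\kappa_r*\varrho_h$ satisfy the same assumptions as $\varrho_h$. So the absolutely continuous part of $|PDb|$ contributes $o(1)$. The singular part contributes at most $2C_0$ times its mass in the $(\delta+r)$-neighborhood of $O$, and these neighborhoods shrink to $\bar O$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:two}]
Let $O$ be open and $E=\{\tau<T_R,\ (\tau,X_\tau)\in O\}$. Put
\[
\theta=\inf\{t\ge\tau:\ |\Delta_t|\ge h\ \text{ or }\ (t,X_t)\notin O\ \text{ or }\ t\ge T_R\}.
\]
By the definition of $\tau$, we have $\theta\downarrow\tau$ as $h\to0$. So Lemma \ref{l:loc} applies to
\[
\varrho_h(t,x)\,dx=\Pb(X_t\in dx,\ \tau\le t<\theta)+\Pb(Y_t\in dx,\ \tau\le t<\theta).
\]
Let $\mathcal N$ be the sum of the $dW$ and $\tilde N$ integrals over $(\tau,\theta]$ in the equation for $\Delta$. By \eqref{haj} and the It\^o isometry,
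\begin{equation}\label{mart}
\E|\mathcal N|^2\le2h^2\iint\varrho_h\Gamma=o(h^2).
\end{equation}
On $E$, right continuity shows that for all small enough $h$ we have $|\Delta_\theta|\ge h$, and there is no large jump in $(\tau,\theta]$. Then
\[
h\le\int_\tau^\theta|b(t,X_t)-b(t,Y_t)|\,dt+|\mathcal N|.
\]
By Fatou's lemma and Lemmas \ref{l:bv} (a) and \ref{l:loc},
\[
\beta(O)=\Pb(E)\le2^d\limsup_{h\to0}\iint\varrho_hG_hb\le2^{d+1}C_0|D^sb|(\bar O).
\]
Shrinking $O$ to a compact set gives the result for compact sets, and hence for Borel sets.
\end{proof}

\section{Entropy estimates -- proof of Theorem \ref{t:ent}}\label{s:ent}

Let $k(y)=c_d\langle y\rangle^{-d-3}$ be a probability density, and let $\bar k=\langle\cdot\rangle^2k\in L^1$. We write $k_h=h^{-d}k(\cdot/h)$, and similarly $\bar k_h$. Fix $n\geq1$ and $h>0$. For a finite configuration $\bx=(x_j)$ and a set $I$ of indices, put
\[
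U(y)=\frac1n\sum_{j\in I}k_h(y-x_j),\qquad\cH_I(\bx)=\int\Phi(U(y))\,dy.
\]
Then $\cH_I$ is non-negative, increases with $I$, and belongs to $C_b^2$. For a Borel vector field $v$ we write $\bv=(v(x_j))_j$ and
\[
Q_h^lv(x)=h^{-l}\int k_h(y-x)|v(y)-v(x)|^l\,dy,\qquad l=1,2.
\]
Since $k$ has a finite second moment,
\begin{equation}\label{Q}
\|Q_h^1v\|_{L^1}\le C_d|Dv|(\Rd),\qquad\|Q^2_hv\|_{L^1}\le C_d\|Dv\|_{L^2}^2.
\end{equation}
We denote by $D^lF[\bv]$ the $l$-th derivative of $F$ in the direction $\bv$.

\begin{lem}\label{l:ent}
For $l=1,2$, \ $\displaystyle|D^l\cH_I(\bx)[\bv]|\le\frac{C_d}n\sum_{j\in I}Q_h^lv(x_j)$.
\end{lem}

\begin{proof}
We write the entropy in a form that contains only differences of positions:
\[
\cH_I(\bx)=\frac1n\sum_{i\in I}\int k_h(y)\log\Big(1+\frac1n\sum_{j\in I}k_h(y+x_i-x_j)\Big)dy.
\]
Differentiate, use $|Dk|+|D^2k|\le Ck$, and then replace $y+x_i$ by $y$. This gives
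\[
|D^l\cH_I(\bx)[\bv]|\le\frac C{n^2}\sum_{i,j\in I}\int\frac{k_h(y-x_i)k_h(y-x_j)}{1+U(y)}\,\frac{|v(x_i)-v(x_j)|^l}{h^l}\,dy.
\]
For $l=2$, the term with the second derivative of the logarithm was estimated by the Cauchy-Schwarz inequality. Now use $|v(x_i)-v(x_j)|\le|v(x_i)-v(y)|+|v(y)-v(x_j)|$. In each of the two resulting terms, the sum over the other index produces the factor $U/(1+U)\le1$.
\end{proof}

A jump may fold the space and increase the entropy by a large amount. The next lemma controls the increase if the particles at which the jump is irregular are discarded.

\begin{lem}\label{l:jump}
Suppose that $|v(x)-v(y)|\le|x-y|(g(x)+g(y))$ for all $x\neq y$, where $g\geq0$ is Borel. Let $I'=\{j\in I:g(x_j)\le\frac14\}$. Then
\[
\cH_{I'}(\bx+\bv)-\cH_I(\bx)-D\cH_I(\bx)[\bv]\le\frac{C_d}n\sum_{j\in I}\big(g^2+\bar k_h*g^2\big)(x_j).
\]
\end{lem}

\begin{proof}
The field $v$ is $\frac12$-Lipschitz on $\{g\le\frac14\}$. By Kirszbraun's theorem, this restriction has a $\frac12$-Lipschitz extension $\tilde v$ to $\Rd$. Distinguishing whether or not both points lie in $\{g\le\frac14\}$, we find
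\begin{align*}
|\tilde v(x)-\tilde v(y)|&\le2|x-y|\big(g(x)+g(y)\big),\\
|(v-\tilde v)(x)-(v-\tilde v)(y)|&\le12|x-y|\big(g(x)+g(y)\big)^2.
\end{align*}
Therefore
\begin{equation}\label{Qg}
Q^1_h(v-\tilde v)+Q_h^2\tilde v\le C(g^2+\bar k_h*g^2).
\end{equation}
We have $\cH_{I'}(\bx+\bv)=\cH_{I'}(\bx+\tilde\bv)\le\cH_I(\bx+\tilde\bv)$. By Taylor's formula, the quantity to be estimated is at most
\[
|D\cH_I(\bx)[\tilde\bv-\bv]|+\sup_{0\le\alpha\le1}|D^2\cH_I(\bx+\alpha\tilde\bv)[\tilde\bv]|.
\]
The first term is controlled by Lemma \ref{l:ent} and \eqref{Qg}.

For the second term, note that $\Psi=\mathrm{id}+\alpha\tilde v$ is a bijection of $\Rd$ which changes distances by a factor between $\frac12$ and $\frac32$. Apply Lemma \ref{l:ent} to the points $\Psi(x_j)$ and the field $\tilde v\circ\Psi^{-1}$. Since $k_h(\Psi(y)-\Psi(x))\le Ck_h(y-x)$, a change of variables gives
\[
Q_h^2(\tilde v\circ\Psi^{-1})(\Psi(x_j))\le CQ_h^2\tilde v(x_j).
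\]
We conclude by \eqref{Qg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ent}]
Take $n$ copies of $Y$ that are conditionally independent given $W$. Let $U_t$ be the function $U$ built from their positions at time $t$. It\^o's formula, Lemma \ref{l:ent} and \eqref{Q} give
\[
\E\int\Phi(U_t)\le\E\int\Phi(U_0)+C_dC_0V.
\]
Let $\mu_t$ be the conditional law of $Y_t$ given $W$, and let $n\to\infty$. By the law of large numbers, $U_t\to k_h*\mu_t$ and $U_0\to k_h*u_0$ in $L^2(\Omega\times\Rd)$. Since $0\le\Phi'(r)\le2r$, both expectations converge. By Jensen's inequality,
\[
\E\int\Phi(k_h*\mu_t)\le\int\Phi(u_0)+C_dC_0V.
\]
Now let $h\to0$. The function $\Phi$ is convex and superlinear, so the result follows from Fatou's lemma and weak lower semicontinuity.
\end{proof}

\section{Counting tubes -- proof of Proposition \ref{p:tube}}\label{s:tube}

\subsection{The particle system}
Fix $s$. We work on $[s,T]$, and ``the noise'' means its increments after time $s$. Put $\zeta=\zeta_s$ if $\tau\wedge T_R>s$, and $\zeta=s$ otherwise. Replace $\tau$ by $(\tau\vee s)\wedge\zeta$. We must show that the measure
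\[
\beta_s(A)=\Pb\big(\tau<\zeta,\ (\tau,X_\tau)\in A\big)
\]
vanishes. By Proposition \ref{p:two},
\begin{equation}\label{bs}
\beta_s\le\beta\le C|D^sb|.
\end{equation}
We stop $X$ and $Y$ at $\zeta$ and delete a possible large jump at that time. Both processes then solve
\[
dZ_t=1_{t\le\zeta}\Big(b(t,Z_t)\,dt+\sigma(t,Z_t)\,dW_t+\int_{|z|<1}p(t,Z_{t-},z)\tilde N(dz,dt)\Big).
\]

Take copies $(X^i,Y^i,\tau^i,\zeta^i)$, $i=1,\dots,n$, that are conditionally independent given the noise. Their initial data are independent, because they are independent of the noise. Put $\Delta^i=X^i-Y^i$ and
\[
h=n^{-1/d}.
\]
We call $(X^i,Y^i)$ a \emph{pair}, and list the $2n$ \emph{particles} as $\mathbf Z=(Z^1,\dots,Z^{2n})$.

Fix an integer $M\ge2$. In the rest of this section, $C$ does not depend on $n$ or $M$, while $C_M$ may depend on $M$. The symbol $o(1)$ refers to $n\to\infty$.

Pair $i$ dies at time $\zeta^i$, unless it is \emph{removed} earlier by the following rule. Whenever some closed ball of radius $h$ contains more than $M$ living particles, remove the living pair of lowest index that has a particle in such a ball. Repeat this until no such ball remains. The condition is closed and the paths are right continuous, so the rule defines at most $n$ removals, made at stopping times.

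Let $\bar\zeta^i\le\zeta^i$ be the resulting lifetimes, so that pair $i$ is alive for $t<\bar\zeta^i$. Let $I_t$ be the set of living particles. The system has three properties:
\begin{itemize}
\item[\bf(P1)] $\Pb(Z_t^j\in dx,\ j\in I_t)\le C_0\,dx$.
\item[\bf(P2)] If $(z,t)$ is an atom of $N$ with $|z|<1$ and $j\in I_t$, then $g(t,Z^j_{t-},z)\le\frac14$.
\item[\bf(P3)] Every ball of radius $h$ contains at most $M$ living particles.
\end{itemize}

We need It\^o's formula for this system. Let $F_I\in C_b^2((\Rd)^{2n})$, $I\subset\{1,\dots,2n\}$, be non-negative functions that increase with $I$, with $F_I$ depending only on $(x_j)_{j\in I}$. Let $\sigma_l$ be the columns of $\sigma$, put $I(z)=\{j\in I:g(t,x_j,z)\le\frac14\}$, and define
\begin{align*}
\cA F_I(t,\bx)={}&DF_I[\mathbf b]+\frac12\sum_lD^2F_I[\boldsymbol\sigma_l]\\
&+\int_{|z|<1}\big(F_{I(z)}(\bx+\mathbf p)-F_I(\bx)-DF_I[\mathbf p]\big)\nu(dz).
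\end{align*}

\begin{lem}\label{l:ito}
Let $\rho\le\rho'$ be stopping times in $[s,T]$, and let $E\in\mathcal F_\rho$. Let $\mathcal R\ge0$ be the total decrease of $F_{I_t}(\mathbf Z_t)$ caused by removals during $(\rho,\rho']$. Then
\[
\E\,1_E\big(F_{I_{\rho'}}(\mathbf Z_{\rho'})+\mathcal R\big)\le\E\,1_E\Big(F_{I_\rho}(\mathbf Z_\rho)+\int_\rho^{\rho'}\cA F_{I_t}(t,\mathbf Z_t)\,dt\Big).
\]
\end{lem}

\begin{proof}
Apply It\^o's formula between the finitely many changes of $I_t$. By (P2), each change can be made in three stages, after the particles have jumped. First, if $N$ has an atom $(z,t)$ with $|z|<1$, pass from $I=I_{t-}$ to $I(z)$. Then delete the other particles whose time $\zeta^i$ has come. Finally carry out the removals.

The first stage has compensator $\int(F_{I(z)}-F_I)(\mathbf Z+\mathbf p)\,\nu(dz)\,dt$, and together with the It\^o terms it gives $\cA F$. This compensator is integrable by (P1), since $1_{g>1/4}\le16g^2$. The second stage does not increase $F$, and the third contributes $-\mathcal R$. The stochastic integrals are martingales by (P1), (H1) and (H2).
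\end{proof}

\begin{lem}\label{l:thin}
$\displaystyle\frac1n\sum_{i=1}^n\Pb(\bar\zeta^i<\zeta^i)\le\frac C{\log M}$.
\end{lem}

\begin{proof}
We take $F_I=\cH_I$. By \eqref{haj} and Lemmas \ref{l:ent} and \ref{l:jump},
\[
\cA\cH_I(t,\bx)\le\frac Cn\sum_{j\in I}\big(Q_h^1b+\Gamma+\bar k_h*\Gamma\big)(t,x_j).
\]
So $\E\int_s^T\cA\cH_{I_t}\,dt\le C$ by (P1) and \eqref{Q}.

At time $s$, before any removal, $U$ is a sum of $n$ independent terms, with $\E U\le2C_0$ and $\int U\le2$. Hence the initial entropy satisfies
\[
\E\int\Phi(U)\le\E\int U^2\le4C_0+\frac4n\int k_h^2\le C,
\]
because $nh^d=1$. By Lemma \ref{l:ito}, the expected total decrease of entropy caused by removals, including those at time $s$, is at most $C$.

Now consider a ball of radius $h$ with more than $M$ living particles. Each of them contributes at least $c$ to $U$ at every point of the ball. The function $\Phi$ is convex and $\Phi'(r)\ge\log(1+r)$. So removing one of these particles lowers the entropy by at least $c|B_h|\log(1+cM)\ge c'n^{-1}\log M$. The lemma follows.
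\end{proof}

\subsection{The estimate in one direction}
Fix an open set $O\subset\R^{1+d}$ and a unit vector $e$. Let $\Pi$ be the orthogonal projection onto $e^\perp$, and put
\[
E^i=\{\tau^i<\zeta^i,\ (\tau^i,X^i_{\tau^i})\in O\},\qquad r_n(O)=\frac1n\sum_{i=1}^n\Pb\big(E^i,\ \bar\zeta^i<\zeta^i\big).
\]

\begin{lem}\label{l:main}
With constants that do not depend on $O$ or $e$,
\[
\beta_s(O)\le r_n(O)+\frac CM|Db|(\bar O)+C_M|\Pi D^sb|(\bar O)+o(1).
\]
\end{lem}

\begin{proof}
\emph{Step I. Set-up.} Put $K=M^3$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=1$ on $(-\infty,4]$ and $\chi=0$ on $[5,\infty)$, and let $\psi=1-\chi$. For $y,y'\in\Rd$ define
\[
\varphi(y,y')=\chi(|\Pi y|)\,\chi\Big(\frac{|y-y'|}K\Big)\big[1-\psi(e\cdot y)\psi(e\cdot y')-\psi(-e\cdot y)\psi(-e\cdot y')\big].
\]
This function is smooth with compact support, takes values in $[0,1]$, and vanishes for $|y|\ge15K$. Put
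\[
m^i_t=1_{t<\bar\zeta^i}\sum_{j\in I_t}\varphi\Big(\frac{Z_t^j-X_t^i}h,\frac{Z_t^j-Y_t^i}h\Big).
\]
This is a smooth count of the living particles in a thin tube, parallel to $e$, between $X^i_t$ and $Y^i_t$.

Let $\theta^i$ be the first time $t\ge\tau^i$ at which one of the following holds:
\begin{itemize}
\item[(0)] $t\ge\bar\zeta^i$ or $(t,X_t^i)\notin O$;
\item[(1)] $|\Pi\Delta_t^i|\ge h$;
\item[(2)] $m_t^i\ge M^2$;
\item[(3)] $|\Delta^i_t|\ge Kh$.
\end{itemize}
Pair $i$ is \emph{active} at time $t$ if $\tau^i\le t<\theta^i$. For $l=1,2,3$, put
\[
\pi_l=\frac1n\sum_{i=1}^n\Pb\big(E^i,\ \theta^i<\bar\zeta^i,\ \text{condition $(l)$ holds at time }\theta^i\big).
\]

We have $\theta^i\le\tau_h^i:=\inf\{t\ge\tau^i:|\Delta_t^i|\ge Kh\}\wedge\zeta^i$. The time $\tau^i_h$ depends only on the $i$-th copy, whose law does not depend on $n$, and $\tau_h^i\downarrow\tau^i$ as $h\to0$. Hence
\begin{equation}\label{short}
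\frac1n\sum_i\E(\theta^i-\tau^i)\to0.
\end{equation}
Moreover, on $E^i$ and outside an event of probability $o(1)$, we have $\tau_h^i<\zeta^i$ and $(t,X_t^i)\in O$ for $\tau^i\le t\le\tau_h^i$. In that case, unless the pair is removed, $\theta^i<\bar\zeta^i$ and one of (1) -- (3) holds at $\theta^i$. Since $\Pb(E^i)=\beta_s(O)$,
\begin{equation}\label{split}
\beta_s(O)\le r_n(O)+\pi_1+\pi_2+\pi_3+o(1).
\end{equation}

Call a living particle \emph{involved} at time $t$ if it lies within distance $30Kh$ of $X^i_t$ for some active pair $i$. Both particles of an active pair are involved. Put
\[
\varrho_h(t,x)\,dx=\frac1n\sum_{j=1}^{2n}\Pb\big(Z^j_t\in dx,\ j\text{ is involved at time }t\big).
\]
By (P1), $\varrho_h\le2C_0$. By (P3), each active pair involves at most $C_M$ particles, so $\iint\varrho_h\to0$ by \eqref{short}. Also, $\varrho_h$ vanishes at distance more than $30Kh$ from $O$. Thus Lemma \ref{l:loc} applies.

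On $E^i$ we have $\Delta^i_{\tau^i}=0$, and hence
\begin{equation}\label{incr}
\Delta^i_{\theta^i}=\int_{\tau^i}^{\theta^i}\big(b(t,X_t^i)-b(t,Y_t^i)\big)dt+\mathcal N^i,
\end{equation}
where $\mathcal N^i$ is the martingale part. As in \eqref{mart},
\begin{equation}\label{mart2}
\frac1n\sum_i\E|\mathcal N^i|^2\le2K^2h^2\iint\varrho_h\Gamma=o(h^2).
\end{equation}

\emph{Step II. The gaps open in the direction $e$.} Apply $\Pi$ to \eqref{incr}. By \eqref{mart2}, Lemma \ref{l:bv} (a) with $r=Kh$, and Lemma \ref{l:loc},
\begin{equation}\label{pi1}
\pi_1\le2^dK\iint\varrho_hG_{Kh}(\Pi b)+o(1)\le C_M|\Pi D^sb|(\bar O)+o(1).
\end{equation}

\emph{Step III. Few particles enter a tube.} The process $m^i$ is of the form considered in Lemma \ref{l:ito}, with $F_I=0$ unless $I$ contains both particles of pair $i$. We estimate the contribution of one living particle $Z=Z^j$ to $\cA m^i$, at a time when the pair $(X,Y)=(X^i,Y^i)$ is active. We omit the time variable. Put $y=(Z-X)/h$ and $y'=(Z-Y)/h$, so that
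\[
|y-y'|<K,\qquad|\Pi(y-y')|<1.
\]

The second factor in $\varphi$ equals $1$ near $(y,y')$. A derivative in $e\cdot y$ of the last factor contributes only if $|e\cdot y|\le5$ and $|\Pi y|\le5$. A derivative in $e\cdot y'$ contributes only if $|e\cdot y'|\le5$ and $|\Pi y'|\le6$. So the drift term is at most
\begin{equation}\label{drift}
\begin{split}
\frac Ch\Big(&1_{|y|\le11}|b(Z)-b(X)|+1_{|y'|\le11}|b(Z)-b(Y)|\\
&+1_{|y|\le30K}|\Pi b(Z)-\Pi b(X)|\Big).
\end{split}
\end{equation}
It is essential that the first two terms, which describe the ends of the tube, do not depend on $K$.

The diffusion and jump terms together are at most
\begin{equation}\label{noise}
C_M1_{|y|\le30K}\big(\Gamma(X)+\Gamma(Y)+\Gamma(Z)\big).
\end{equation}
For $|y|\le30K$ this follows from Taylor's formula, \eqref{haj} and $\varphi\ge0$. For $|y|>30K$, the function $\varphi$ and its derivatives vanish at $(y,y')$. If both $X$ and $Z$ belong to $I(z)$, then by \eqref{haj} the jump at most halves their distance. So the contribution after the jump vanishes too.

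Apply Lemma \ref{l:bv} (a) to \eqref{drift}, with $r=11h$ in the first two terms and $r=30Kh$ in the third. Then sum over living $j$ and active $i$. Only involved particles occur. By (P3), each occurs at most $CM$ times in the first two terms of \eqref{drift}, and at most $C_M$ times in the third term and in \eqref{noise}. Therefore
\[
\frac1n\sum_i\E\int_{\tau^i}^{\theta^i}(\cA m^i)^+dt\le CM\iint\varrho_hG_{11h}b+C_M\iint\varrho_h\big(G_{30Kh}(\Pi b)+\Gamma\big).
\]
On $E^i$ we have $m^i_{\tau^i}\le CM$ by (P3), since $\varphi(y,y)=0$ for $|y|\ge10$. Lemma \ref{l:ito} between $\tau^i$ and $\theta^i$, together with Lemma \ref{l:loc}, now gives
\[
M^2\pi_2\le CM\beta_s(O)+CM|D^sb|(\bar O)+C_M|\Pi D^sb|(\bar O)+o(1).
\]
By \eqref{bs}, we conclude that
\begin{equation}\label{pi2}
\pi_2\le\frac CM|Db|(\bar O)+C_M|\Pi D^sb|(\bar O)+o(1).
\end{equation}

\emph{Step IV. The tubes have bounded overlap.} Fix $t$ and $x\in\Rd$. Let $J$ be the set of active pairs $i$ with $x\in\cT_t^i:=\cT_h(X_t^i,Y_t^i)$. We claim that $\#J\le M^2$.

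For $i\in J$, let $x_i^+$ and $x_i^-$ be the positions of the two particles, ordered so that $e\cdot x_i^-\le e\cdot x_i^+$. Since $x\in\cT^i_t$ and $|\Pi\Delta_t^i|<h$,
\[
e\cdot x_i^--h\le e\cdot x\le e\cdot x_i^++h,\qquad|\Pi(x_i^\pm-x)|\le2h.
\]
If $J\ne\emptyset$, choose $i_0\in J$ with $e\cdot x_{i_0}^+$ maximal. Then for every $i\in J$,
\[
e\cdot x_{i_0}^--2h\le e\cdot x_i^+\le e\cdot x_{i_0}^+,\qquad|\Pi(x_i^+-X_t^{i_0})|\le4h.
\]
So the particle at $x_i^+$ contributes exactly $1$ to $m_t^{i_0}$. The pair $i_0$ is active, and hence $\#J\le m_t^{i_0}<M^2$. This proves the claim.

By Lemma \ref{l:bv} (b) with $r=h$, and since $h^{-d}=n$,
\[
\frac1{nh}\sum_i\E\int_{\tau^i}^{\theta^i}|b(t,X_t^i)-b(t,Y_t^i)|\,dt
\le\iint\varrho_hG_hb+C\,\E\int_s^T\!\!\sum_{i\text{ active}}|Db_t|(\cT_t^i)\,dt.
\]
The sets $\{t\}\times\cT_t^i$ lie within distance $(K+1)h$ of $O$. By the claim, the last term is at most $CM^2|Db|(\bar O)+o(1)$. Now \eqref{incr}, \eqref{mart2} and Lemma \ref{l:loc} yield $K\pi_3\le CM^2|Db|(\bar O)+o(1)$. Since $K=M^3$,
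\begin{equation}\label{pi3}
\pi_3\le\frac CM|Db|(\bar O)+o(1).
\end{equation}
The lemma follows from \eqref{split}, \eqref{pi1}, \eqref{pi2} and \eqref{pi3}.
\end{proof}

\subsection{Conclusion}
Alberti's theorem \cite{Al} states that for $f\in BV(\Rd;\Rd)$, the density of $D^sf$ with respect to $|D^sf|$ is a matrix of rank one $|D^sf|$-a.e. Applying it to $b_t$ for a.e.\ $t$, we get
\[
D^sb=\eta\otimes\xi\,|D^sb|,
\]
where $\eta$ and $\xi$ are Borel fields of unit vectors on $\R^{1+d}$, and $\eta$ spans the range of the matrix.

\begin{proof}[Proof of Proposition \ref{p:tube}]
Let $\eps>0$, and let $e_1,\dots,e_q$ be an $\eps$-net in the unit sphere. Let $\Pi_l$ be the projection onto $e_l^\perp$. By inner regularity, there are disjoint compact sets $A_l\subset\{|\eta-e_l|\le\eps\}$ whose union carries all the mass of $|D^sb|$ except at most $\eps$. Choose open sets $O_l\supset A_l$ with disjoint closures. Then
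\[
\sum_l|\Pi_lD^sb|(\bar O_l)\le\eps|D^sb|(\R^{1+d})+\eps\le C\eps.
\]
By \eqref{bs}, the complement of $\bigcup O_l$ has $\beta_s$-measure at most $C\eps$.

The removal rule does not depend on $O_l$ or $e_l$, and the sets $O_l$ are disjoint. So $\sum_lr_n(O_l)\le C/\log M$ by Lemma \ref{l:thin}. Summing the estimate of Lemma \ref{l:main} over $l$ and letting $n\to\infty$, we obtain
\[
\beta_s(\R^{1+d})\le\frac C{\log M}+\frac CM|Db|(\R^{1+d})+C_M\,\eps.
\]
Let first $\eps\to0$ and then $M\to\infty$. It follows that $\beta_s=0$.
\end{proof}

\section{The forward equation -- proof of Proposition \ref{p:fp}}\label{s:fp}

Let $\mathcal C$ be the class of $f\in C^2(\Rd)$ with $|D^lf|\le C\langle x\rangle^{-l}$ for $l=0,1,2$. Considering the cases $|p|\le\langle x\rangle/2$ and $|p|>\langle x\rangle/2$ separately, we see that
\[
|f(x+p)-f(x)-p\cdot Df(x)|\le C|p|^2\langle x\rangle^{-2}\qquad\text{for }f\in\mathcal C.
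\]
So $L^*f$ is bounded by (G) and (H3). Let $\chi_R=\chi(|\cdot|/R)$, with $\chi$ as in Section \ref{s:tube}. The same estimate shows that
\begin{equation}\label{bp}
L^*(\chi_Rf)\to L^*f\quad\text{boundedly and pointwise as }R\to\infty.
\end{equation}
In particular, a probability solution satisfies \eqref{weak} for all $\phi\in\mathcal C$.

We use two known results. The first is a special case of the superposition principle of R\"ockner, Xie and Zhang \cite{RXZ}. Consider a L\'evy type operator with Borel characteristics, for which the drift, the diffusion matrix and the second moment of the jump kernel are bounded. Then every solution of the forward equation in the class of probability measures is the family of marginals of a c\`adl\`ag solution of the martingale problem. The second result is that every c\`adl\`ag solution of the martingale problem for \eqref{gen} has the law of a solution of \eqref{sde}, see \cite[Chapter XIV]{Ja} and \cite{Ku11}.

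\begin{proof}[Proof of Proposition \ref{p:fp} {\bf(a)}]
The map $\Theta(x)=x/\langle x\rangle$ is a diffeomorphism from $\Rd$ onto $B_1$, and its components belong to $\mathcal C$. For $\phi\in C_c^2(\Rd)$ we have $\phi\circ\Theta\in\mathcal C$ and $L^*(\phi\circ\Theta)=(\mathcal L\phi)\circ\Theta$. Here $\mathcal L$ has, at the point $\Theta(x)$, drift $L^*\Theta(x)$, diffusion matrix $D\Theta\,a\,D\Theta^T$, and fully compensated jumps $\Theta(x+p)-\Theta(x)$. We set $\mathcal L=0$ outside $B_1$.

By (G) and (H3), the superposition principle applies to $\mathcal L$ and the images of $u_t\,dx$ under $\Theta$. Let $\Xi$ be the resulting process. Extend $\phi_R=\chi_R\circ\Theta^{-1}$ by zero. Optional stopping for $1-\phi_R(\Xi_t)$ gives
\[
\Pb\big(\phi_R(\Xi_t)=0\text{ for some }t\le T\big)\le\int(1-\chi_R)u_0+\int_0^T\!\!\int|L^*\chi_R|\,u_t.
\]
The right-hand side tends to zero by \eqref{bp}. So almost every path of $\Xi$ stays in a compact subset of $B_1$. Then $\Theta^{-1}(\Xi)$ is a c\`adl\`ag solution of the martingale problem for $L^*$ with densities $u_t$, and the result follows.
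\end{proof}

For part (b) we combine a dissipativity estimate with the Hahn-Banach theorem, in the spirit of Echeverr\'ia \cite{Ec}.

\begin{proof}[Proof of Proposition \ref{p:fp} {\bf(b)}]
Let $\mathbb X=L^1([0,T]\times\Rd,\,w\,dx\,dt)$. For $\phi\in C_c^\infty([0,T)\times\Rd)$, put $f_\phi=-\partial_t\phi-L^*\phi$. Choose $\bar\phi\in C_c^\infty(\Rd)$ with $|\phi|\le\bar\phi$. Outside the support of $\bar\phi$ we have $|L^*\phi|\le L^*\bar\phi$, so $f_\phi\in\mathbb X$ by (C).

Let $\alpha\ge0$ and $\phi_\alpha=\phi-\alpha(T-t)$. Let $\Lambda$ be smooth and convex, with $\Lambda=0$ on $(-\infty,0]$ and $0\le\Lambda'\le1$. Then $\Lambda(\phi_\alpha)$ is a non-negative test function, and $L^*\Lambda(\phi_\alpha)\ge\Lambda'(\phi_\alpha)L^*\phi$ by convexity. Hence (C) gives
\begin{align*}
-\frac d{dt}\int\Lambda(\phi_\alpha)w&=\int\Lambda'(\phi_\alpha)\big(f_\phi-\alpha+L^*\phi\big)w\\
&\le\int(f_\phi-\alpha)^+w+\lambda\int\Lambda(\phi_\alpha)w.
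\end{align*}
Integrate backwards from $T$ and let $\Lambda(r)\uparrow r^+$. Since $u_0\le c_0w$ and $\int u_0=1$, we obtain $\int u_0\,\phi(0,\cdot)\le q(f_\phi)$, where
\[
q(f):=\inf_{\alpha\ge0}\Big(\alpha T+c_0\int_0^T\!\!\int e^{\lambda t}(f-\alpha)^+w\,dx\,dt\Big).
\]

The functional $q$ is sublinear and continuous on $\mathbb X$. So the linear map $f_\phi\mapsto\int u_0\,\phi(0,\cdot)$ is well defined, and by the Hahn-Banach theorem it has an extension to $\mathbb X$ that is dominated by $q$. This extension has the form $f\mapsto\iint uf\,dx\,dt$ with $u/w\in L^\infty$. Taking $\alpha=0$ shows that $0\le u\le c_0e^{\lambda t}w$. Taking $\alpha=1$, with $f$ the indicator of a bounded set, shows that $\iint u\le T$.

By construction, $u$ solves \eqref{fp} in the sense of distributions with initial value $u_0$. It therefore has a version, with the same bounds, that satisfies \eqref{weak} for every $t$. Finally take $\phi=\chi_R$ in \eqref{weak}. By \eqref{bp} and $\iint u\le T$, we get $\int u_t=1$ for all $t$.
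\end{proof}

\end{document}
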